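\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Tor}{Tor}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\title[Periodicity formula for irreducible characters]{Periodicity formula for the irreducible characters of quantum affine algebras at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
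\begin{abstract}
The irreducible integrable characters of level $k$ of a quantum affine algebra of type $ADE$, at a root of unity of order $\ell$, are expanded in Weyl--Kac characters. Here $\ell$ is prime to $2h(k+h)$, and $h$ is the Coxeter number. The coefficients are series in $q^\ell$ that depend only on the residue of $\ell$ modulo $k+h$. For $A_1^{(1)}$ this gives a closed formula for the irreducible vacuum character, with modular coefficients. The formula is read off from the Euclidean algorithm for $k+2$ and $\ell$.
\end{abstract}
\maketitle

\section{Introduction}
We prove a periodicity law for the irreducible characters of quantum affine algebras at roots of unity. We use it to compute the vacuum characters of $A_1^{(1)}$ in closed form.

In the basic representation, the divided powers of the Chevalley generators can be computed with vertex operators. Ikeda, Mizukawa, Nakajima and Yamada \cite{imny} obtained their mixed expansion of the rectangular Schur functions in this way. Vertex operators also decide whether the lattice generated by the divided powers stays irreducible modulo a prime or at a root of unity \cite{dkk,cj,bk}. Beyond level one much less is known. In characteristic $p$, Mathieu \cite{ma} showed that the Weyl module of Steinberg weight is reducible, and Lai \cite{lai} constructed many homomorphisms between Weyl modules. We treat the problem at roots of unity.

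The main result has the following shape. Let $V(\la)$ be the integrable irreducible module of level $k$ over an untwisted affine Lie algebra of type $ADE$. Let $L_\ell(\la)$ be the irreducible module over Lusztig's quantum group at a primitive $\ell$-th root of unity. Put $\kappa=k+h$ and $q=e^{-\delta}$, and assume that $\ell$ is prime to $2h\kappa$. With suitably normalized highest weights, the ``periodicity formula'' (Theorem \ref{main}) is
\[
\ch L_\ell(\la)=\sum_\mu c_{\mu\la}(q^\ell)\,\ch V(\mu),
\]
where the sum is finite and \emph{the series $c_{\mu\la}(x)$ depend only on $\ell$ modulo $\kappa$}. They are determined by an explicit count of lattice paths. Thus the infinitely many decomposition matrices of a given level reduce to finitely many.

The tensor product theorem reduces $\kappa$ modulo $\ell$, and periodicity reduces $\ell$ modulo $\kappa$. For the vacuum module of $A_1^{(1)}$ the two steps can be alternated to the end (Theorem \ref{euclid}). For instance, for every odd $\ell\equiv3\pmod 5$,
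\begin{equation}\label{RR}
\ch L_\ell(3\Lambda_0)=\mathsf G(q^\ell)\ch V(3\Lambda_0)-q^{(\ell+2)/5}\,\mathsf H(q^\ell)\ch V(\Lambda_0+2\Lambda_1),
\end{equation}
where $\mathsf G$ and $\mathsf H$ are the Rogers--Ramanujan functions. For a general highest weight we obtain a recursion, finite in each degree, and not a closed formula. We do not treat $\gcd(\kappa,\ell)>1$ or positive characteristic.

Several ingredients have a history. The link between quantum groups and configuration spaces is due to Bezrukavnikov, Finkelberg and Schechtman \cite{bfs}. Determining stalks from purity and duality is the method of Kazhdan and Lusztig \cite{kl}; it was applied to these sheaves by Sawin \cite{saw}, see also \cite{sw}. Our paths resemble the Hecke paths of \cite{mu,hp}. Our wall-crossing operators form a scattering diagram in the sense of \cite{ks}, and our Weyl group action is a version of that of Chinta and Gunnells \cite{cg}. The finite type counterpart of our bar involution is found in \cite{lrs}. To our knowledge the periodicity and the Euclidean formula are new.

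Section \ref{paths} defines the paths, and Section \ref{result} states the results. Sections \ref{walls} and \ref{bar} construct a bar involution from wall-crossing operators. Sections \ref{small} and \ref{conf} show that its canonical basis gives the irreducible characters. In Section \ref{proof} we rewrite the involution in terms of paths and prove the theorems.

\section{Combinatorics of Paths}\label{paths}
\subsection{Weights}
Let $\mathfrak g$ be of type $A_r^{(1)}$, $D_r^{(1)}$ or $E_r^{(1)}$. We use the notation of \cite{kac}. In particular $\mathring\Delta$ is the finite root system, $\mathring\mu$ is the finite part of a weight $\mu$, and $h=(\rho|\delta)$. The length of $w\in W$ is written $|w|$. Put
\begin{align*}
P_\kappa&=\{\mu\in\mathfrak h_\R^*\ ;\ (\mu|\alpha_i)\in\Z\ (0\le i\le r),\ (\mu|\delta)=\kappa\},\\
\mathcal A_\kappa&=\{a\in P_\kappa\ ;\ (a|\alpha_i)>0\ (0\le i\le r),\ (a|a)=0\}.
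\end{align*}
The set $\mathcal A_\kappa$ is finite. The weights $a-\rho$ represent the dominant weights of level $\kappa-h$ modulo $\R\delta$.

Let $t$ be an indeterminate and put $\xi=t^{-1}-t$. A bar denotes the substitution $t\mapsto t^{-1}$ in all coefficients.

\subsection{Moves}
Let $\ell$ be an integer prime to $\kappa$. Fix $a\in\mathcal A_\kappa$, and a point $z$ infinitesimally close to $\mathring a$ in a generic direction. A \emph{move} at an integral finite weight $y$ is a triple $(\alpha,u,v)\in\mathring\Delta\times\Z_{\ge0}\times\Z_{>0}$ such that
\begin{equation}\label{move}
(y|\alpha)\equiv u+\ell v\pmod\kappa .
\end{equation}
It leads to $y-u\alpha$, and its \emph{time} is
\[
\tau=\frac{u+(z-y|\alpha)}{v}.
\]
A move is \emph{idle} if $u=0$.

\begin{Def}
A path from $a$ is a sequence $\mathring a=y_0\to y_1\to\dots\to y_p$ $(p\ge0)$ of non-idle moves with times $0<\tau_1<\dots<\tau_p$. Its degree is the sum of the products $uv$ over its moves. Its defect is
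\[
\mathrm{def}=\sum_{j=1}^p\#\{\text{idle moves at $y_j$ with time in }(\tau_j,\tau_{j+1})\},\qquad \tau_{p+1}=\infty.
\]
\end{Def}
There are finitely many paths of each degree, and their defects are finite.

\subsection{The path matrix}
For $a,b\in\mathcal A_\kappa$ put
\[
\Psi^{\kappa,\ell}_{ba}(t,x)=\sum_{w\in W}(-t)^{-|w|}\sum\xi^{p}\,t^{-\mathrm{def}}\,x^{\deg/\kappa},
\]
where the inner sum is over the paths from $a$ that end at the finite part of $wb$. Proposition \ref{key} will show that the direction of $z$ is irrelevant. The integer $\ell$ enters only through (\ref{move}). Hence \emph{$\Psi^{\kappa,\ell}$ depends only on $\ell$ modulo $\kappa$}.

\begin{exam}
Take $A_1^{(1)}$, $\kappa=5$ and $\ell=3$, and identify $y$ with $(y|\alpha_1)$. The paths of degree $5$ from $1$ to its own orbit are
\[
1\to-1,\qquad 1\to3\to11,\qquad 1\to-5\to-9,\qquad 1\to3\to5\to9 .
\]
They contribute $-\xi t^{-3}$, $\xi^2t^{-2}$, $\xi^2t^{-2}$ and $-\xi^3t^{-1}$. Thus $\Psi_{11}=1-t\xi x+\cdots$. The path $1\to3$ gives $\Psi_{31}=\xi x^{1/5}+\cdots$.
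\end{exam}

\section{Main Result}\label{result}
\begin{thm}\label{main}
Let $\kappa\ge h$ and let $\ell$ be prime to $\kappa$.
\begin{enumerate}
\item There is a unique matrix $C=C^{\kappa,\ell}(t,x)$ such that $C=\Psi^{\kappa,\ell}\,\overline C$ and $C-1$ has entries in $t\,x^{1/\kappa}\Z[t][[x^{1/\kappa}]]$. It depends only on $\ell$ modulo $\kappa$.
\item If $\ell>1$ is also prime to $2h$, then for all $a\in\mathcal A_\kappa$,
\begin{equation}\label{formula}
\ch L_\ell(a-\rho)=\sum_{b\in\mathcal A_\kappa}C^{\kappa,\ell}_{ba}(1,q^\ell)\,\ch V(b-\rho).
\end{equation}
\item $\Psi^{\kappa,-\ell}$ is the transpose of $\Psi^{\kappa,\ell}$. If $\ell\equiv\pm1\pmod\kappa$, then $C^{\kappa,\ell}=1$.
\end{enumerate}
\end{thm}

Reduction modulo $\kappa$ may produce an $\ell$ that is not prime to $2h$. So for \emph{every} positive $\ell$ prime to $\kappa$ we write $\mathcal X_\ell(a-\rho)$ for the right hand side of (\ref{formula}). We set $\mathcal X_\ell(\la-c\delta)=q^c\mathcal X_\ell(\la)$. Let $f\mapsto f^{[\ell]}$ be the substitution $e^\mu\mapsto e^{\ell\mu}$.

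\begin{thm}\label{product}
Let $\la,\pi$ be dominant integral weights, with $(\la|\alpha_i)<\ell$ for all $i$ and with $(\la+\rho|\delta)$ prime to $\ell$. Then
\[
\mathcal X_\ell(\la+\ell\pi)=\mathcal X_\ell(\la)\,\ch V(\pi)^{[\ell]}.
\]
\end{thm}

Now let $\mathfrak g$ be of type $A_1^{(1)}$, with $\Lambda_1=\Lambda_0+\alpha_1/2$. Start from coprime $\kappa_0=k+2$ and $\ell_0=\ell$. For $i=1,2,\dots$ let $\ell_i$ be the remainder of $\ell_{i-1}$ modulo $\kappa_{i-1}$. If $\ell_i\equiv\pm1\pmod{\kappa_{i-1}}$, stop and put $s=i-1$. Otherwise write
\[
\kappa_{i-1}=k_i\ell_i+\kappa_i,\qquad 2\le\kappa_i\le\ell_i+1 .
\]
Here $k_i\ge1$, so the process ends. Let
\[
m^{k}_j(x)=\sum_{n\ge0}\dim V(k\Lambda_0)_{k\Lambda_0+j\alpha_1-n\delta}\;x^n .
\]
Up to a power of $x$ these are the string functions, computed explicitly in \cite{kp}.

\begin{thm}\label{euclid}
Let $\ell>1$ be odd and prime to $\kappa=k+2$. Then
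\[
\ch L_\ell(k\Lambda_0)=\sum_{0<b<\kappa}f_b(q^\ell)\,q^{(b^2-1)/4\kappa}\ch V\bigl((\kappa-1-b)\Lambda_0+(b-1)\Lambda_1\bigr),
\]
where
\[
f_b(x)=\sum_{j_1,\dots,j_s\in\Z}\mathrm{sg}(b_s)\prod_{i=1}^s m^{k_i}_{j_i}(x)\,x^{(E_i-E_{i-1})/\ell_i}.
\]
Here $b_0=b$, $b_i=b_{i-1}-2\ell_ij_i$ and $E_i=(b_i^2-1)/4\kappa_i$. The sign $\mathrm{sg}(b_s)$ is $\pm1$ if $b_s\equiv\pm1\pmod{2\kappa_s}$, and $0$ otherwise. Up to a common rational power of $x$, the $f_b$ are modular functions for a congruence subgroup.
\end{thm}

\begin{exam}
For $k=3$ and $\ell\equiv3\pmod5$ we have $s=1$ and $(\ell_1,k_1,\kappa_1)=(3,1,2)$. Also $m^1_j=x^{j^2}/\varphi(x)$, where $\varphi(x)=\prod_{n\ge1}(1-x^n)$. Hence
\begin{align*}
f_1&=\varphi(x)^{-1}\sum_j(-1)^jx^{(5j^2-j)/2}=\mathsf G(x),\\
f_3&=-x^{1/5}\varphi(x)^{-1}\sum_j(-1)^jx^{(5j^2-3j)/2}=-x^{1/5}\mathsf H(x).
\end{align*}
This is (\ref{RR}).
\end{exam}

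\section{Wall-crossing operators}\label{walls}
In this section and the next, $\kappa$ and $\ell$ are any coprime positive integers. Let $\mathcal S$ be the space of sums $\sum_{\mu\in P_\kappa}f_\mu e^\mu$, $f_\mu\in\Z[t^{\pm1}]$, supported in finitely many sets $\mu-Q_+$. An operator $A$ is \emph{unipotent} if
\[
Ae^\mu=e^\mu+\sum_{\mu'<\mu}A(\mu,\mu')e^{\mu'}.
\]
Each entry of a product of such operators involves only a finite interval of weights. Limits are taken entry by entry. Functions on $P_\kappa$ act as diagonal operators. We put $X^\beta=e^{-\ell\beta}$ and $x=X^\delta=q^\ell$.

A real root $\beta$ is \emph{singular} for $\mu$ if $\ell$ divides $(\mu|\beta)$, and \emph{regular} otherwise. Put $\ep_\beta(\mu)=1$ or $0$ accordingly. For $\epsilon$ in $\mathbb E=\mathfrak h^*_\R/\R\delta$ define
\[
n(\epsilon,\mu)=\begin{cases}
\phantom{-}\#\{\beta>0\text{ singular for }\mu\ ;\ (\epsilon|\beta)>0\}&\text{if }(\epsilon|\delta)<0,\\
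-\#\{\beta>0\text{ singular for }\mu\ ;\ (\epsilon|\beta)<0\}&\text{if }(\epsilon|\delta)>0.
\end{cases}
\]
In both cases, for $w\in W$,
\begin{equation}\label{cocycle}
n(\epsilon,\mu)-n(w\epsilon,w\mu)=\sum_{\beta>0>w\beta}\ep_\beta(\mu)\sgn(\epsilon|\beta).
\end{equation}
Put $n_\eta(\mu)=n(\eta-\mu,\mu)$. For $w\in W\ltimes\ell Q$ put $k_\eta(w,\mu)=n_\eta(\mu)-n_{w\eta}(w\mu)$. By (\ref{cocycle}) this is a finite sum of signs, and the sum makes sense for every $\eta$.

For a positive real root $\beta$ and $v\in\Z$, consider the affine function $\gamma=(\beta,v)$ and its reflection:
\[
\gamma(\eta)=(\eta|\beta)-\ell v,\qquad s_\gamma\mu=\mu-\gamma(\mu)\beta .
\]
The \emph{walls} in $\mathbb E$ are $H_\gamma=\{\gamma=0\}$ and $H_\infty=\{(\eta|\delta)=\kappa\}$. As $\kappa$ and $\ell$ are coprime, the $H_\gamma$ cut out on $H_\infty$ the hyperplanes $(\eta|\alpha)\in\Z$, $\alpha\in\mathring\Delta$. Define
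\[
B_\gamma e^\mu=\begin{cases}e^\mu+\xi e^{s_\gamma\mu}&(\gamma(\mu)>0),\\ t^{-1}e^\mu&(\gamma(\mu)=0),\\ e^\mu&(\gamma(\mu)<0).\end{cases}
\]
We call the term $e^{s_\gamma\mu}$ a \emph{jump}. Put $\phi(y)=(1-t^2y)(1-t^{-2}y)/(1-y)^2$. Let $D$ be the function on finite weights which is invariant under the finite Weyl group, and which for dominant $z$ is
\[
D(z)=\prod_{\alpha\in\mathring\Delta_+}\ \prod_{u\in\Z,\ u>(z|\alpha)}\phi(t^{-2\hgt\alpha}x^u)^{-1}.
\]

\begin{Def}
To a crossing of $H_\gamma$ at $\eta$, in the direction of decreasing $\gamma$, attach the unipotent operator
\[
e^\mu\mapsto e^\mu+\xi\,t^{k_\eta(s_\gamma,\mu)}e^{s_\gamma\mu}\quad(\gamma(\mu)>0),\qquad e^\mu\mapsto e^\mu\quad(\gamma(\mu)\le0).
\]
To a crossing of $H_\infty$ at $\eta$, in the direction of decreasing level, attach $e^\mu\mapsto D(\mathring\mu-\mathring\eta)e^\mu$. Opposite crossings get the inverse operators. For a generic polygonal curve from $\eta$ to $\eta'$, let $\Theta(\eta\to\eta')$ be the product over its crossings, the first crossing acting first.
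\end{Def}
On a finite interval of weights only finitely many factors are nontrivial. A downward crossing of $H_\gamma$ lowers $n_\eta(\mu)$ by one if $\gamma(\mu)=0$, and does not change it otherwise. Hence, for a curve that avoids $H_\infty$,
\begin{equation}\label{gauge}
t^{n_{\eta'}}\,\Theta(\eta\to\eta')\,t^{-n_\eta}=\prod B_\gamma^{\pm1}.
\end{equation}

\begin{prop}\label{consistent}
$\Theta(\eta\to\eta')$ depends only on $\eta$ and $\eta'$.
\end{prop}
\begin{proof}
On a fixed interval of weights, the crossing operators are constant on the facets of a finite hyperplane arrangement. So it suffices to consider a small loop around a generic point $\eta_0$ of a face of codimension two. Let $\Pi$ be the set of $\gamma$ that vanish at $\eta_0$, and let $W'$ be the group generated by their reflections.

\underline{Case 1}: $\eta_0\notin H_\infty$. By (\ref{gauge}) we may use the operators $B_\gamma$, $\gamma\in\Pi$. If $\Pi$ has at most one element there is nothing to prove. Otherwise it is a positive system of type $A_1\times A_1$, $A_2$ or $A_1^{(1)}$, and the two halves of the loop meet its walls in the two reflection orders. Since $\mu-\eta_0$ has nonzero level, it lies in the Tits cone of $W'$ or in its negative.

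On a free orbit of $W'$, the entries of either product count monotone paths in the Bruhat graph with weight $\xi^{\rm length}$. By Dyer's theorem \cite[Theorem 5.3.4]{bb} this count is the polynomial $\widetilde R(\xi)$, for every reflection order.

Suppose that each weight $\mu$ of the orbit lies on exactly one wall of $\Pi$. Replace $\mu$ by two nearby points, one on each side of that wall, so as to obtain a free orbit. At a point $\eta$ of the loop, send the one on the side of $\eta$ to $t^{-1}e^\mu$ and the other to $e^\mu$. These surjections intertwine the crossing operators. For the wall through $\mu$ this is the identity $t+\xi=t^{-1}$. For any other wall it holds because the reflection fixes the crossing point. So this case follows from the free one. If $\mu$ lies on all the walls, no jumps occur.

\underline{Case 2}: $\eta_0\in H_\infty$. We may assume $\Pi\neq\emptyset$. Then $\Pi$ consists of $\gamma_0+j\iota$ and $\gamma_1+j\iota$ for $j\ge0$, where $\iota=\gamma_0+\gamma_1=\ell((\,\cdot\,|\delta)-\kappa)$. Let $\alpha$ be the finite part of the root of $\gamma_0$. If $\gamma_0(\mu)=0$, there are no jumps, and the two values of $D$ agree by symmetry.

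Any other orbit consists of a weight $\mu$ with $\gamma_0(\mu)=u>0$, the weight $\mu'=s_{\gamma_0}\mu$, and their translates by $u\ell\,\Z\delta$. Since $k_{\eta_0}$ is a cocycle on $W'$, all jumps have coefficient $\xi$ in the basis $t^{k_{\eta_0}(w,\mu)}e^{w\mu}$, $w\in W'$. The element $w_1=s_{\gamma_1}s_{\gamma_0}$ sends $\mu$ to $\mu-u\ell\delta$, and a root $\beta$ to $\beta-\ell(\beta|\alpha)\delta$. Among $\ell$ consecutive roots $\alpha'+j\delta$, exactly one is singular. Therefore
\[
k_{\eta_0}(w_1,\mu)=\sum_{\alpha'\in\mathring\Delta,\ (\alpha'|\alpha)>0}(\alpha'|\alpha)\sgn(\eta_0-\mu|\alpha')=-2\hgt\alpha,
\]
where the height refers to the chamber of $\mathring\mu-\mathring\eta_0$. By symmetry $k_{\eta_0}(w_1^{-1},\mu')$ has the same value. So in the new basis, translation by $-u\ell\delta$ is multiplication by $y=t^{-2\hgt\alpha}x^u$.

Put $c=\xi/(1-y)$. After cancelling a common factor of $D$, the equality of the two halves of the loop reads
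\[
\begin{pmatrix}1&cy\\0&1\end{pmatrix}\begin{pmatrix}\phi(y)&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\c&1\end{pmatrix}
=\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&0\\0&\phi(y)\end{pmatrix}\begin{pmatrix}1&cy\\0&1\end{pmatrix}.
\]
This holds because $\phi(y)=1-c^2y$.
\end{proof}

\section{The bar involution}\label{bar}
If $\beta$ is regular for $\mu$, put $S_\beta e^\mu=e^{\mu-j\beta}$, where $0<j<\ell$ and $j\equiv(\mu|\beta)\pmod\ell$. Then $S_\beta^2e^\mu=X^\beta e^\mu$. If $\beta$ is singular, put $S_\beta e^\mu=0$. Define
\[
J_\beta=1+tS_\beta,\qquad R_\beta=\overline J_\beta J_\beta^{-1},\qquad Y_\beta=t^{1-\ep_\beta}R_\beta,\qquad F_\beta=\frac{1-t^2X^\beta}{1-X^\beta}.
\]
Let $F$ be the product of the $F_\beta$ over the positive real roots. An index $i$ stands for $\alpha_i$.

Take a generic curve from $\epsilon$ to $\epsilon'$ in $\mathbb E$. To a downward crossing of $\beta^\perp$ at $\epsilon_0$, for $\beta$ a positive real root, attach
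\[
R_{\beta,\epsilon_0}=t^{-n(\epsilon_0,\cdot)}\,R_\beta\,t^{n(\epsilon_0,\cdot)}.
\]
Upward crossings get the inverse. Let $R(\epsilon\to\epsilon')$ be the ordered product. Fix a generic strictly dominant $\theta$. Write $\pm\infty$ for the limit of $s\theta$ as $s\to\pm\infty$, and put
\[
R=R(\theta\to-\theta),\qquad G=\Theta(+\infty\to-\infty).
\]
The operators $R$ for the various levels commute with multiplication by $e^{\ell\pi}$, for integral $\pi$.

\begin{lem}\label{R}
$R(\epsilon\to\epsilon')$ depends only on its end points. Moreover $R=\overline F\,G$ and $R\,\overline R=1$.
\end{lem}
\begin{proof}
Dilate the curve by a large factor. The values of $D$ tend to $1$. Near a crossing of $\beta^\perp$ the curve meets the walls $(\beta,v)$ in succession, and by (\ref{cocycle})
\[
k_\eta(s_\gamma,\mu)=n(\epsilon_0,\mu)-n(\epsilon_0,s_\gamma\mu)-\ep_\beta(\mu).
\]
In the upward direction at most one jump can occur. Up to conjugation by $t^{n(\epsilon_0,\cdot)}$, the upward product is therefore $1-\xi S_\beta/(1-X^\beta)$ on regular weights, and $1-\xi t^{-1}X^\beta/(1-X^\beta)$ on singular ones. Both equal $\overline F_\beta R_\beta^{-1}$. So the first two claims follow from Proposition \ref{consistent}.

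Finally $n(-\epsilon,\cdot)=-n(\epsilon,\cdot)$ gives $\overline{R_{\beta,\epsilon}}=R_{\beta,-\epsilon}^{-1}$. Hence $\overline R=R(-\theta\to\theta)=R^{-1}$.
\end{proof}

By the usual triangular argument, for each $\mu$ there is a unique element
\[
N_\mu\in e^\mu+\sum_{\mu'<\mu}t\Z[t]\,e^{\mu'}\qquad\text{with}\qquad R\,\overline N_\mu=N_\mu .
\]

Put $\hat s_i=(S_i+\ep_i)s_i$. It is an involutive permutation of the monomials. It does not lower $\mu$ when $(\mu|\alpha_i)\le0$. Put
\[
\sigma_i=Y_is_i=J_i^{-1}\hat s_iJ_i .
\]
These operators act on finite sums of monomials whose coefficients are rational functions of $t$ and the $X^\beta$. There we have $wY_\beta w^{-1}=Y_{w\beta}$ and $Y_{-\beta}=Y_\beta^{-1}$. Along a reduced gallery, $t^{n(w\theta,\cdot)}R(\theta\to w\theta)$ is the ordered product of the $t^{-1}Y_\beta$. So Lemma \ref{R} gives the braid relations, and $w\mapsto\sigma_w$ is an action of $W$.

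The operator $\sigma_ww^{-1}$ is a product of the $Y_\beta$ with $\beta>0>w^{-1}\beta$. For strictly dominant $\mu$ we may therefore expand
\[
\Alt e^\mu=\sum_{w\in W}(-1)^{|w|}\sigma_we^\mu
\]
in $\mathcal S$. At $t=1$ this is the Weyl--Kac numerator. Let $\dom$ be the projection onto the strictly dominant monomials. Call $f\in\mathcal S$ \emph{alternating} if $\hat s_iJ_if=-J_if$ for all $i$. A coset of $\Z\alpha_i$ will be called a \emph{string}.

\begin{lem}\label{alt}
If $f$ is alternating, then $f=\Alt(\dom f)$.
\end{lem}
\begin{proof}
If $s_iw>w$, then $\sigma_we^\mu$ is finite on each string. Pairing $w$ with $s_iw$ shows that $\Alt e^\mu$ is alternating. For $w\ne1$, the functional $(\,\cdot\,|w\rho-\rho)$ is positive on $w\mu$, and on $-\beta$ when $\beta>0>w^{-1}\beta$. It is non-positive on dominant weights. Hence $\dom\Alt e^\mu=e^\mu$.

It remains to see that a nonzero alternating $f$ has $\dom f\neq0$. Let $\mu$ be maximal in its support. It is also maximal in the support of $J_if$, so $\hat s_i$ must lower it. Thus $(\mu|\alpha_i)>0$ for all $i$.
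\end{proof}

\begin{prop}\label{tilde}
Write a strictly dominant weight as $a=\mu+\ell\pi$, with $\pi$ dominant integral and $1\le(\mu|\alpha_i)\le\ell$. Then
\[
\widetilde N_a=N_\mu\sum_{w\in W}(-1)^{|w|}e^{\ell(w(\pi+\rho)-\rho)}
\]
is alternating and fixed by $f\mapsto R\overline f$. Moreover $\dom\widetilde N_a\equiv e^a$ modulo $t\Z[t]$.
\end{prop}
\begin{proof}
Invariance under $f\mapsto R\overline f$ is clear. For $w\neq1$ some $(w(\pi+\rho)-\rho|\alpha_i)$ is at most $-2$, which gives the congruence. The reflection $s_i$ multiplies the sum over $W$ by $-X_i^{-1}$. So we must show that $J_iN_\mu$ is finite on each string and fixed by $X_i^{-1}\hat s_i$.

Write $R=R_iR'=R''R_i$, with $R'=R(\theta\to-s_i\theta)$ and $R''=R(s_i\theta\to-\theta)$. Neither involves the root $\alpha_i$, so $R'e^\nu$ and $R''e^\nu$ are finite on each string. Put
\[
K=J_iR\overline J_i^{\,-1}=\overline J_iR'\overline J_i^{\,-1}=J_iR''J_i^{-1}.
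\]
On a string, the last two expressions have the coprime denominators $1-t^{-2}X_i$ and $1-t^2X_i$. Hence $Ke^\nu$ is finite on each string. On the string of $\nu$ it equals $e^\nu$.

By (\ref{cocycle}) we have $s_iR''s_i=t^{\ep_i}R't^{-\ep_i}$. Also $\hat s_iJ_i=t^{1-\ep_i}\overline J_is_i$. It follows that $K$ commutes with $\hat s_i$.

Now $f=J_iN_\mu$ satisfies $K\overline f=f$ and $f\equiv e^\mu$ modulo $t\Z[t]$. These conditions determine $f$ string by string, and show that it is finite on each. Since $X_i^{-1}\hat s_ie^\mu=e^\mu$, the element $X_i^{-1}\hat s_if$ satisfies the same conditions.
\end{proof}

\section{The small quantum group}\label{small}
In this section and the next, $\ell>1$ is prime to $2h\kappa$, and $\zeta$ is a primitive $\ell$-th root of unity. We fix a logarithm of $\zeta$.

Let $\mathbf f$ be Lusztig's braided Hopf algebra with divided powers, specialized at $\zeta$. Let $\ff$ be the subalgebra generated by the $\theta_i$. We use the quantum Frobenius theory of \cite[35.1, 35.4, 35.5.2]{lu2}. The $\theta_i^{(\ell)}$ normalize $\ff$ and generate a copy of $U(\mathfrak n)$, and multiplication $U(\mathfrak n)\otimes\ff\to\mathbf f$ is bijective. In particular
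\begin{equation}\label{chf}
\ch\ff=\prod_{\beta>0}\Bigl(\frac{1-X^\beta}{1-e^{-\beta}}\Bigr)^{\mult\beta}.
\end{equation}

The standard form on $\ff$, with $(\theta_i,\theta_i)=1$, is nondegenerate. Indeed the PBW root vectors lie in $\ff$, and the form on PBW monomials factors over the roots \cite{da2}. Up to units, the $n$-th power of a real root vector has norm $[n]!$. Up to units and signs, the root vectors of degree $m\delta$ have Gram matrix $([ma_{ij}])_{1\le i,j\le r}$. This matrix is nonsingular when $\ell\nmid m$ \cite[Corollary 2.1]{bek}. So the form is nondegenerate on the monomials with real exponents less than $\ell$ and no imaginary factor of degree in $\ell\Z\delta$. These monomials are counted by (\ref{chf}).

For $\mu\in\mathfrak h_\R^*$ let $Z(\mu)\cong\ff$ be the Verma module of the small quantum group with highest weight $\mu-\rho$. Let $\mathcal L(\mu)$ be its quotient by the radical of the contravariant form. For $a=\mu+\ell\pi$ as in Proposition \ref{tilde},
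\begin{equation}\label{steinberg}
\ch L_\ell(a-\rho)=\ch\mathcal L(\mu)\,\ch V(\pi)^{[\ell]}.
\end{equation}
This is Lusztig's tensor product theorem \cite{lu1}, whose proof applies here. Namely, the $\theta_i^{(\ell)}$ kill the highest vector of $L_\ell(\mu-\rho)$. So that module is generated by $\ff$ and equals $\mathcal L(\mu)$. Its tensor product with the Frobenius pull-back of $V(\pi)$ is self-dual and has only one singular line, hence is irreducible.

\begin{lem}\label{generic}
Let $\mu\in P_\kappa$ and $\nu>0$. Let $\epsilon$ be a generic integral point of $\nu^\perp\subset\mathbb E$, and put $\mu'=\mu+s\epsilon$ for a generic rational $s$. Consider $\Tor^{\ff}_j(\C,\mathcal L(\mu'))$ for $j>0$, in depths at most $\nu$.

If $\nu$ is a multiple of a real root $\beta$ which is regular for $\mu$, it consists of one line, in the depth of $S_\beta^je^\mu$. In all other cases it vanishes.
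\end{lem}
\begin{proof}
The contravariant form on $Z(\mu)$ is $(f,\Gamma g)$, where
\[
\Gamma g=\sum\zeta^{-2(\mu-\rho\,|\deg g_{(2)})}\,g_{(1)}\,\mathsf S(g_{(2)})
\]
and $\mathsf S$ is the braided antipode. This follows by induction on the depth. The same formula defines $\Gamma$ on $\mathbf f$ and on $U(\mathfrak n)$. The quantum Kac--Kazhdan formula \cite[4.1.16]{jo}, \cite{da1} gives
\[
\det\Gamma|_{\mathbf f_\nu}=\prod_{\beta>0}\prod_{n\ge1}\bigl(1-\zeta^{n(\beta|\beta)-2(\mu|\beta)}\bigr)^{\mult\beta\,\cdot\,\dim\mathbf f_{\nu-n\beta}}.
\]
There is no extra scalar, because both sides are polynomials in the $\zeta^{-2(\mu|\alpha_i)}$ with constant term $1$.

Filter $\mathbf f$ by the number of factors $\theta_i^{(\ell)}$. The associated graded Hopf algebra is $U(\mathfrak n)\otimes\ff$. On the symmetric algebra of $\mathfrak n$, the map $\Gamma$ multiplies a generator of root $\beta$ by $1-\zeta^{-2\ell(\mu|\beta)}$. Dividing the determinants gives the sum formula for the Jantzen filtration:
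\[
\sum_{j>0}\ch Z(\mu')^j=\ch Z(\mu')\sum_{\beta>0}\mult\beta\,\Bigl({\sum_n}'e^{-n\beta}-{\sum_n}''e^{-n\ell\beta}\Bigr).
\]
Here $\sum'$ is over $n\ge1$ with $\zeta^{2(\mu'|\beta)}=\zeta^{n(\beta|\beta)}$. The sum $\sum''$ is over all $n\geq1$ if $\zeta^{2\ell(\mu'|\beta)}=1$, and is empty otherwise.

In depths at most $\nu$, only roots proportional to $\nu$ contribute. The terms of the imaginary roots cancel, since $\zeta^{2m\kappa}=1$ exactly when $\ell\mid m$. The terms of a singular real root cancel too. So $Z(\mu')=\mathcal L(\mu')$ in these depths, except in the regular real case.

In that case let $Z_j$ and $\mathcal L_j$ be the modules in the depth of $S_\beta^je^\mu$, and put $\chi_j=\ch Z_j-\ch Z_{j+1}+\cdots$. The sum formula bounds the character of the radical of $Z_j$ by $\chi_{j+1}$. Hence $\ch\mathcal L_j\ge\chi_j$. It also shows that $\mathcal L_{j+1}$ is a composition factor of that radical. So the radical equals $\mathcal L_{j+1}$, and the $Z_j$ form a minimal free resolution of $\mathcal L_0$.
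\end{proof}

\section{Configuration spaces}\label{conf}
Let $\mu$ be a rational weight and let $\nu=\sum\nu_i\alpha_i\in Q_+$. Let $\mathbb A^\nu=\prod_i\mathrm{Sym}^{\nu_i}\C$ be the space of coloured configurations. Let $\mathbb G^\nu$ be the open set where no point is at $0$.

On the configurations of distinct nonzero points, take the rank one local system with the following monodromies. A point of colour $i$ going round one of colour $j$ gives $\zeta^{2(\alpha_i|\alpha_j)}$. An exchange of two points of the same colour gives $-\zeta^2$. A point of colour $i$ going round $0$ gives $\zeta^{-2(\mu-\rho|\alpha_i)}$. Let $K_{\mu,\nu}$ be its perverse intermediate extension to $\mathbb A^\nu$. By \cite[Part II]{bfs}, where the Cartan matrix is arbitrary for this result, the stalk at the origin is
\[
H^{-j}(K_{\mu,\nu})_0=\Tor_j^\ff(\C,\mathcal L(\mu))_{\text{depth }\nu}.
\]
Rational weights are covered by rescaling the bilinear form and extracting a root of $\zeta$.

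The monodromy is finite, so Saito's theory of weights \cite{sai} applies. We normalize $K_{\mu,\nu}$ to have weight $0$. For a complex $\omega$ put
\[
[\omega]=\sum_{i,j}(-1)^it^{-j}\dim\mathrm{gr}^W_jH^i(\omega).
\]
Dilations contract $\mathbb A^\nu$ to the origin. So the stalk at the origin equals $R\Gamma(K_{\mu,\nu})$, the costalk equals $R\Gamma_c(K_{\mu,\nu})$, and both are pure. Therefore
\[
\mathcal N_\mu:=\sum_\nu[(K_{\mu,\nu})_0]\,e^{\mu-\nu}=\sum_{\nu,j}(-t)^j\dim\Tor_j^\ff(\C,\mathcal L(\mu))_{\text{depth }\nu}\;e^{\mu-\nu}.
\]
In particular $\mathcal N_\mu\equiv e^\mu$ modulo $t\Z[t]$, and
\begin{equation}\label{euler}
\ch\mathcal L(\mu)=e^{-\rho}\,\ch\ff\cdot\mathcal N_\mu|_{t=1}.
\end{equation}

Define a unipotent operator by $M(\mu,\mu-\nu)=[R\Gamma_c(\mathbb G^\nu,K_{\mu,\nu})]$. The stratum of $\mathbb A^\nu$ where exactly $\nu'$ of the points are at $0$ is $\mathbb G^{\nu-\nu'}$. Near it the local system is an external product. So on this stratum
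\begin{equation}\label{factor}
K_{\mu,\nu}=(K_{\mu,\nu'})_0\otimes K_{\mu-\nu',\nu-\nu'}.
\end{equation}
The Verdier dual of $K_{\mu,\nu}$ is its complex conjugate. Computing $R\Gamma_c$ stratum by stratum thus gives
\begin{equation}\label{dual}
\overline{\mathcal N}_\mu=M\mathcal N_\mu,\qquad\text{and hence}\qquad M\overline M=1.
\end{equation}

For a unipotent $A$ and $\epsilon\in\nu^\perp$, define the Schur complement
\[
A^\epsilon(\mu,\mu-\nu)=\sum(-1)^{p-1}A(\mu_0,\mu_1)\cdots A(\mu_{p-1},\mu_p).
\]
The sum is over the chains $\mu=\mu_0>\dots>\mu_p=\mu-\nu$ with $(\epsilon|\mu-\mu_j)>0$ for $0<j<p$.

\begin{lem}\label{toric}
Let $\mu,\nu,\epsilon,\mu'$ be as in Lemma \ref{generic}. There are complexes $\omega,\omega'$ with the same Betti numbers such that
\[
M^\epsilon(\mu,\mu-\nu)=-\xi[\omega],\qquad M(\mu',\mu'-\nu)=-\xi[\omega'],
\]
and $\dim H_c^*(\mathbb G^\nu,K_{\mu',\nu})=2\dim H^*(\omega')$.
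\end{lem}
\begin{proof}
Suppose first that the monodromy along the dilation orbits is nontrivial. Then the same holds for $\mu'$, and for some factor of each chain. Everything vanishes.

Otherwise let $T=(\C^*)^{\hgt\nu}/\C^*$ and $\Sigma=\prod_i\mathfrak S_{\nu_i}$. The local system descends to an open subset of $T$. Let $\widetilde K$ be its $\Sigma$-equivariant intermediate extension, of weight $0$. Then $R\Gamma_c(\mathbb G^\nu,K_{\mu,\nu})$ is the tensor product of $R\Gamma_c(T,\widetilde K)^\Sigma$ with a two-dimensional factor of class $-\xi$, coming from $\C^*$.

Raising each coordinate of colour $i$ to the power $(\epsilon|\alpha_i)$ defines a character $g:T\to\C^*$. Put $\mathcal K=(g_!\widetilde K)^\Sigma$. Passing from $\mu$ to $\mu'$ twists $\mathcal K$ by a generic rank one local system $\mathcal E$ on $\C^*$. With $j:\C^*\to\C$, put
\[
\omega=R\Gamma_c(\C,Rj_*\mathcal K),\qquad \omega'=R\Gamma_c(\C^*,\mathcal K\otimes\mathcal E).
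\]
Both functors send a perverse sheaf on $\C^*$ to a vector space in degree zero, whose dimension is the Euler characteristic of the sheaf. The first is Deligne's fibre functor; see \cite{katz}. So the Betti numbers agree.

To compute $[\omega]$, choose a smooth complete $\Sigma$-invariant fan for $T$ that refines the braid arrangement and the hyperplane $\epsilon=0$. On its toric variety $g$ extends to a proper map to $\mathbb P^1$. By proper base change, $[\omega]$ is the sum of $[R\Gamma_c(T,\widetilde K)^\Sigma]$ and of contributions from the torus orbits over $0$.

The interior of a cone $\mathfrak c$ lies in an open braid cone $\mathfrak b$. The latter divides the points into $p$ blocks of increasing modulus. Modulo $\Sigma$, this is a chain $\mu_0>\dots>\mu_p$. The stabilizer of $\mathfrak b$ fixes it pointwise. Along the orbit of $\mathfrak c$, the local system specializes to the external product of those of the blocks, and it has scalar monodromy in each normal direction.

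Along rays with $\epsilon=0$ we extend by zero, so cones with such a ray contribute nothing. Along rays with $\epsilon>0$ we take the direct image. A rank one local system on $\C^*$ has $[R\Gamma]=-[R\Gamma_c]$. Hence a cone all of whose rays have $\epsilon>0$ contributes
\[
(-1)^{\dim\mathfrak c}\,(-\xi)^{-1}M(\mu_0,\mu_1)\cdots M(\mu_{p-1},\mu_p).
\]

We sum the signs over such $\mathfrak c$ inside a fixed $\mathfrak b$. If $\epsilon>0$ on all rays of $\mathfrak b$, the sum is $(-1)^{p-1}$. Otherwise it is, up to sign, the Euler characteristic of the part $\epsilon>0$ of the base simplex of $\mathfrak b$, relative to the part $\epsilon>0$ of its boundary. These two sets are both empty or both contractible, so the sum is $0$. The values of $\epsilon$ on the rays of $\mathfrak b$ are the numbers $(\epsilon|\mu-\mu_j)$. Hence $-\xi[\omega]=M^\epsilon(\mu,\mu-\nu)$.
\end{proof}

\begin{prop}\label{stalk}
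On $P_\kappa$ we have $M=\overline R$. Consequently $\mathcal N_\mu=N_\mu$.
\end{prop}
\begin{proof}
We compare the entries $(\mu,\mu-\nu)$ by induction on $\hgt\nu$. Let $d$ be their difference. By induction $d=M^\epsilon-\overline R^{\,\epsilon}$. Also $d+\overline d=0$, because $M\overline M=R\overline R=1$.

Compute $\overline R=R^{-1}$ along the line $\epsilon+s\theta$, with $s$ increasing. This gives $\overline R=A_-A_0A_+$, where the three factors involve the roots on which $\epsilon$ is negative, zero and positive. The Schur complement of such a product is the entry of $A_0$. We have $A_0=R_{\beta,\epsilon}^{-1}$ if $\nu$ is a multiple of a real root $\beta$, and $A_0=1$ otherwise. Note that
\[
R_\beta^{-1}=1+\xi\sum_{j\ge1}(-1)^jt^{1-j}S_\beta^j .
\]

Suppose that $\nu$ is not a multiple of a regular real root. By Lemma \ref{generic} and (\ref{factor}), $K_{\mu',\nu}$ is extended by zero from $\mathbb G^\nu$ and has no cohomology. So $M^\epsilon=0=\overline R^{\,\epsilon}$, by Lemma \ref{toric}.

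Suppose that $\nu$ is a multiple of a regular $\beta$, and write $S_\beta e^\mu=e^{\mu-\nu_1}$. The extension by zero of $K_{\mu',\nu}|_{\mathbb G^\nu}$ is perverse. Invert (\ref{factor}) in the Grothendieck group, using Lemma \ref{generic}. We find that its composition factors are $K_{\mu',\nu}$ and, if $\nu_1\le\nu$, $K_{\mu'-\nu_1,\nu-\nu_1}$.

If $e^{\mu-\nu}$ is not of the form $S_\beta^je^\mu$, both factors have no cohomology, and again $d=0$. If $e^{\mu-\nu}=S_\beta^je^\mu$, each has one-dimensional cohomology, so $\dim H^*(\omega')\le1$. By (\ref{dual}) and Lemma \ref{generic}, $M(\mu',\mu'-\nu)=(-1)^j\xi t^{1-j}$. So $H^*(\omega')$ is a line in a degree of the parity of $j-1$, and the same holds for $\omega$. Thus
\[
d=(-1)^j\xi\,(t^c-t^{c'})
\]
for some integers $c,c'$. Now $d+\overline d=0$ says that $t^c-t^{c'}$ is bar invariant. This forces $c=c'$.

The last claim follows from (\ref{dual}) and the uniqueness of $N_\mu$.
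\end{proof}

\section{Proof of the main theorem}\label{proof}
Let $\kappa$ and $\ell$ again be any coprime positive integers. Put
\[
T_i=F_i(1-\sigma_i)-1,\qquad \mathfrak m=\prod_{\alpha\in\mathring\Delta_+}\prod_{u\ge1}\phi(t^{2\hgt\alpha}x^u)^{-1}.
\]
The $T_i$ are Demazure--Lusztig operators. They satisfy the braid relations and $(T_i-t^2)(T_i+1)=0$. We need Cherednik's symmetrizer identity in the twisted group algebra of $W$:
\begin{equation}\label{symm}
\sum_{w\in W}T_w=\mathfrak m\,F\sum_{w\in W}(-1)^{|w|}\sigma_w .
\end{equation}
Here the coefficient of each $\sigma_w$ is expanded in the $X^\beta$, $\beta>0$, and the left hand side converges coefficientwise in $t$ and $X$. See \cite[Section 3]{pp} for the identity. The value of $\mathfrak m$ is Macdonald's constant term \cite{ch}, \cite[Section 4]{mpw}.

Let $0^+$ be the limit of $s\theta$ as $s\to+0$. Put
\[
G_+=t^{n_{0^+}}\,\Theta(+\infty\to0^+),\qquad U_i=-t^{-1}\bigl(s_iB_{(\alpha_i,0)}-\xi\bigr).
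\]

\begin{lem}\label{intertwine}
$G_+\overline T_i=U_iG_+$ on finite sums of monomials.
\end{lem}
\begin{proof}
Write $B_v=B_{(\alpha_i,v)}$. Go from $+\infty$ to a distant point just above $H_{(\alpha_i,0)}$, and then follow this wall to $0^+$. This gives $G_+=G'E$, where $E=B_1B_2B_3\cdots$, and $G'$ is the left hand side of (\ref{gauge}) for the second part of the curve.

The reflection $s_i$ permutes the $(\beta,v)$ with $\beta\ne\alpha_i$ and preserves $D$. It changes $n_\eta(\mu)$ by an amount that is constant along the second part. So the mirror image of that part has the operator $s_iG's_i$. Proposition \ref{consistent} gives $B_0G'=s_iG's_iB_0$. Hence $G'$ commutes with $U_i$.

It remains to show that $EH=s_iB_0E$, where
\begin{equation}\label{H}
H=\xi-t\overline T_i=t^{-\ep_i}s_i+\xi\,\frac{1-\hat s_i}{1-X_i}.
\end{equation}
Within a string, let $e_m$ be the monomial with $(\mu|\alpha_i)=m$. For $m\le0$ we have $Ee_m=e_m$. Also $He_0=t^{-1}e_0$, and for $m<0$,
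\[
He_m=t^{\ep_i}e_{-m}-\xi\sum_{0<v\ell<-m}e_{m+2v\ell}=E^{-1}e_{-m}.
\]
So the identity holds on $e_m$ for $m\le0$. Both $H$ and $s_iB_0$ satisfy $Z^2=1+\xi Z$, so it holds on $He_m$ as well. These vectors span the finite sums.
\end{proof}

The next proposition is the source of the periodicity.

\begin{prop}\label{key}
For $a\in\mathcal A_\kappa$ we have
$\dom\bigl(R\,\overline{\Alt e^a}\bigr)=\sum_b\Psi^{\kappa,\ell}_{ba}(t,q^\ell)\,e^b$.
\end{prop}
\begin{proof}
Write $\langle\mu,f\rangle$ for the series in $q$ that multiplies $e^\mu$ in $f$. Below $0^+$ the curve meets only walls with $v\le0$, and a jump across such a wall ends at a non-dominant weight. Also $n_{0^+}$ vanishes on strictly dominant weights. Thus $\dom G=\dom G_+$. By Lemma \ref{R} and (\ref{symm}),
\begin{equation}\label{step}
\langle b,R\,\overline{\Alt e^a}\rangle=\overline{\mathfrak m}^{\,-1}\sum_w\langle b,G_+\overline T_we^a\rangle .
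\end{equation}
The matrix $U_i$ is symmetric, and $U_ie^\mu=-t^{-1}e^{s_i\mu}$ if $(\mu|\alpha_i)>0$. So Lemma \ref{intertwine} gives
\begin{equation}\label{term}
\langle b,G_+\overline T_we^a\rangle=(-t)^{-|w|}\langle w^{-1}b,G_+e^a\rangle .
\end{equation}

Let $\eta\in H_\infty$ have finite part $z$. We compute $G_+e^a$ along the ray $s\eta$, $s>0$. Let $\gamma=(\beta,v)$ be a wall with $v>0$ and $\gamma(\mu)=u\ge0$. Then $(\mathring\beta,u,v)$ is a move at $\mathring\mu$, and the ray meets the wall at
\begin{equation}\label{time}
\frac1s=\frac{(\eta|\beta)}{\ell v}=1+\frac\tau\ell .
\end{equation}
Conversely, every move with $\tau>-\ell$ comes from exactly one wall. So the walls are met in the order of their times, \emph{whatever $\ell$ is}.

For $s>1$ there is no jump from $a$, because $\eta$ is close to $a$. The crossing of $H_\infty$ multiplies $e^a$ by $\overline{\mathfrak m}$. The sequences of jumps for $s<1$ are the paths from $a$. At the first jump $n_{s\eta}(a)=0$, so by (\ref{gauge}) a path has the coefficient $\xi^pt^{-\mathrm{def}}$. Each jump lowers $(\mu|\mu)$ by $2\ell uv$. So a path ending at the finite part of $wb$ produces the monomial $x^{\deg/\kappa}e^{wb}$. Substitute this in (\ref{step}) and (\ref{term}).
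\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{product}]
We may assume $\ell>0$. Write $\dom\widetilde N_a=\sum_bC_{ba}e^b$. By Lemma \ref{alt} and Propositions \ref{tilde} and \ref{key}, we have $C=\Psi(t,q^\ell)\overline C$ and $C\equiv1$ modulo $t\Z[t]$. A dominant weight below $a$ has smaller norm than $a$, so $C-1$ involves only positive powers of $q$. The equation determines $C$ degree by degree, and shows that it is a series in $x^{1/\kappa}=q^{\ell/\kappa}$. This proves (1).

Set $t=1$ in $\widetilde N_a=\sum_bC_{ba}\Alt e^b$, and divide by the Weyl--Kac denominator. With $a=\mu+\ell\pi$ we obtain
\[
\mathcal X_\ell(a-\rho)=e^{-\rho}\,N_\mu|_{t=1}\prod_{\beta>0}\Bigl(\frac{1-X^\beta}{1-e^{-\beta}}\Bigr)^{\mult\beta}\ch V(\pi)^{[\ell]}.
\]
This proves Theorem \ref{product}. Together with (\ref{chf}), (\ref{steinberg}), (\ref{euler}) and Proposition \ref{stalk}, it proves (2).

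For (3), fix a bound on the degree. By (\ref{term}), only the $w$ in a finite set contribute to (\ref{step}), and this set depends only on the residue of $\ell$. Enlarge it to include those that contribute to $\Psi^{\kappa,-\ell}_{ab}$. Now take $\ell$ very large in its residue class. By (\ref{H}), $\overline T_ie^\mu=-t^{-1}e^{s_i\mu}$ when $0<(\mu|\alpha_i)<\ell$. So, up to the given degree,
\[
\Psi^{\kappa,\ell}_{ba}=\overline{\mathfrak m}^{\,-1}\sum_w(-t)^{-|w|}\langle b,G_+e^{wa}\rangle .
\]

Compute this along a ray through a point $\eta$ close to $b$. No jump with $s<1$ can end in $b+\R\delta$. So all jumps have negative times, and $H_\infty$ again contributes $\overline{\mathfrak m}$. The restriction $\tau>-\ell$ is void for large $\ell$.

A move $(\alpha,u,v)$ for $\ell$ at $y$ corresponds to the move $(-\alpha,u,v)$ for $-\ell$ at $y-u\alpha$, with the opposite time. So the reversed sequences of jumps are the paths for $-\ell$ from $b$ to $wa$. Their degrees agree. Idle moves correspond in the same way, and $n_{s\eta}(b)=0$ at the last jump, so the power of $t$ is $t^{-\mathrm{def}}$. Hence $\Psi^{\kappa,\ell}_{ba}=\Psi^{\kappa,-\ell}_{ab}$.

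For $\ell=1$ every real root is singular, so $R=1$ and $\sigma_i=s_i$. Proposition \ref{key} gives $\Psi^{\kappa,1}=1$. Therefore $\Psi^{\kappa,-1}=1$ as well, and $C^{\kappa,\pm1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
Label $\mathcal A_\kappa$ by the integers $b=(a|\alpha_1)$, $0<b<\kappa$. Put $f^{\kappa,\ell}_b(x)=C^{\kappa,\ell}_{b1}(1,x)$, and extend it to an odd $2\kappa$-periodic function of $b$. The first formula of the theorem is (\ref{formula}) with $f_b=f_b^{\kappa,\ell}$. The numerator of $\mathcal X_\ell((\kappa-2)\Lambda_0)$ is
\[
e^{\kappa\Lambda_0}\sum_{b\in\Z}f_b^{\kappa,\ell}(q^\ell)\,q^{(b^2-1)/4\kappa}\,e^{b\alpha_1/2}.
\]

Periodicity gives $f^{\kappa_{i-1},\ell_{i-1}}=f^{\kappa_{i-1},\ell_i}$. Apply Theorem \ref{product} for $\ell_i$, with $\la=(\kappa_i-2)\Lambda_0$ and $\pi=k_i\Lambda_0$. Comparing the coefficients of $e^{b_{i-1}\alpha_1/2}$ gives
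\begin{equation}\label{rec}
f^{\kappa_{i-1},\ell_{i-1}}_{b_{i-1}}(x)=\sum_{j_i\in\Z}f^{\kappa_i,\ell_i}_{b_i}(x)\,m^{k_i}_{j_i}(x)\,x^{(E_i-E_{i-1})/\ell_i}.
\end{equation}
By Theorem \ref{main}(3), $f^{\kappa_s,\ell_s}_{b_s}=\mathrm{sg}(b_s)$. Iterating (\ref{rec}) gives the formula for $f_b$.

Up to a power of $x$ that depends only on $k$, the series $x^{-j^2/k}m^k_j(x)$ is a string function. It depends only on $j$ modulo $k$, and it is modular of weight $-1/2$ for a congruence subgroup \cite{kp}. Moreover
\[
\frac{j_i^2}{k_i}+\frac{E_i-E_{i-1}}{\ell_i}=\frac{(k_ib_{i-1}-2\kappa_{i-1}j_i)^2-k_i^2}{4k_i\kappa_{i-1}\kappa_i}.
\]
Split (\ref{rec}) according to $j_i$ modulo $k_i\kappa_i$. Up to a common power of $x$, each part is the product of one $f^{\kappa_i,\ell_i}_{b_i}$, a string function, and a unary theta series of weight $1/2$. Modularity follows by induction.
\end{proof}

\end{document}
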